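\documentclass[10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\rd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\one}{\mathbf 1}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Av}[1]{\Bigl\langle #1\Bigr\rangle}
\renewcommand{\Re}{\operatorname{Re}}
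\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Delocalization of the quantum random energy model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the quantum random energy model on $N$ spins, that is, the Anderson model on the hypercube $\{0,1\}^N$ with a Gaussian potential. We prove that, for every fixed nonzero transverse field, all but a vanishing fraction of the eigenvectors have fractal dimension one. They are spread over $2^{N-o(N)}$ configurations, and their participation entropy is $N\log2-o(N)$. This confirms the predicted value of the fractal dimension in the middle of the spectrum, with no smallness assumption on the disorder. The proof starts with absorbing potentials at sparse sites and restores the true potentials one at a time. It rests on (1) small-set expansion of the resulting scattering probabilities, and (2) a martingale argument that amplifies this expansion and preserves it until only $2^{\gamma N}$ absorbing sites remain, for any $\gamma>0$.
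\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Derrida introduced the random energy model as the simplest spin glass \cite{Derrida}: each configuration of $N$ spins receives an independent Gaussian energy of variance $N$. Goldschmidt added a transverse field \cite{Goldschmidt}, and the resulting operator is called the quantum random energy model (QREM). It is an Anderson model on the hypercube. This makes it a basic test of the proposal that many-body localization and its failure can be understood through Anderson localization in configuration space \cite{AGKL}.

Laumann, Pal and Scardicchio \cite{LPS,BLPS} predicted that the QREM has a many-body mobility edge, with ergodic eigenvectors in the middle of the spectrum for every nonzero field. Later work predicted an intermediate phase at nonzero energy density, where eigenvectors occupy about $2^{DN}$ configurations with a fractal dimension $0<D<1$ \cite{FFI,BFSTV}. The value $D=1$ distinguishes the ergodic phase from this intermediate one. It is expected at zero energy density, which is where almost all eigenvalues lie. See \cite{MTB} for recent numerical work on $D$.

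The rigorous theory concerns the thermodynamics and the edge of the spectrum. Manai and Warzel proved Goldschmidt's formula for the free energy \cite{MW1}. They then showed that the low-lying eigenvectors are localized in the spin glass phase and delocalized in the paramagnetic phase \cite{MW2}. These eigenvectors are perturbations of those of one of the two terms of the Hamiltonian, and they form an exponentially small fraction of the spectrum. In the middle of the spectrum the two terms have comparable size, and neither is a perturbation of the other.

For other Anderson models, extended states are known on trees \cite{Klein,AW}, and quantum ergodicity is known on expanders with few short cycles \cite{AS}. Eigenvector delocalization has been proved for one-dimensional random band matrices up to the predicted bandwidth \cite{YY,ER}. Very recent preprints establish absolutely continuous spectrum on $\mathbb Z^d$ for fixed $d\ge3$ and small disorder \cite{OpenAI}, and delocalization in finite volume at weak disorder \cite{FV}. The hypercube has unbounded dimension and many short cycles, its degree is only logarithmic in its volume, and the disorder in the QREM is not small. We use no result from these papers, and have not compared our method with theirs.

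In this paper we prove that $D=1$ for almost all eigenvectors of the QREM, for every nonzero field; see Theorem~\ref{thm:main}.

\subsection{Main ideas}

Call a site \emph{open} if its potential has been replaced by $-\ii$. The resolvent between the open sites defines a unitary scattering matrix $S$. \emph{Closing} a site means restoring its real potential. If that potential has the Cauchy law, then $S$ changes by a martingale increment, and the matrix $K=(|S_{ij}|^2)$ changes on average by a step of Gaussian elimination. We close the sites in random order and show that the remaining ones stay well coupled to each other. The argument has three steps.
\begin{enumerate}
\item When the open sites have a small constant density, $K$ expands all sets of size $2^{(1-\gamma)N}$, after a small part of its mass is discarded (Lemma~\ref{lem:initial}).
\item Closing more sites essentially squares the expansion constant. After $O(\log N)$ repetitions, most of the mass of $K$ is on entries of nearly the smallest possible size (Lemma~\ref{lem:short}).
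\item This flatness persists until only $2^{\gamma N}$ sites are open (Lemma~\ref{lem:long}).
\end{enumerate}
The main difficulty is to keep the discarded mass from growing. We close the sites that carry it at a higher rate, and then it decays exponentially. The same decay absorbs the error caused by the potential being Gaussian rather than Cauchy.

Several ingredients have a history. Replacing a Cauchy potential by an imaginary one is due to Lloyd \cite{Lloyd}, and the version for scattering matrices is the Poisson kernel of \cite{MPS}. Open sites are B\"uttiker's probes \cite{Buttiker}. The self-consistent equation in Section~\ref{sec:initial} is that of the coherent potential approximation \cite{Soven}. Controlling randomized Gaussian elimination by a matrix martingale, as in step (3), is an idea of Kyng and Sachdeva \cite{KS}.

\medskip
\paragraph{\bf Organization.} Section~\ref{sec:model} states the result. Section~\ref{sec:apriori} constructs the closing process, and Section~\ref{sec:spread} states the three lemmas above. They are proved in Sections~\ref{sec:initial} and~\ref{sec:steps}. Section~\ref{sec:proof} deduces the theorem, and Section~\ref{sec:open} lists open problems.

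\subsection{Model and main results}\label{sec:model}

\begin{definition}[Quantum random energy model]
Let $\cQ=\{0,1\}^N$ and $n=2^N$, and let $A$ be the adjacency matrix of the hypercube $\cQ$. For $\sigma>0$, set
\begin{equation}
H=N^{-1/2}A+V,
\end{equation}
where $V$ is diagonal with independent centered Gaussian entries $V_x$ of variance $\sigma^2$. Their density is denoted by $\varrho$.
\end{definition}

With $\Gamma=1/\sigma$, the operator $\Gamma\sqrt N H$ is the QREM with transverse field $\Gamma$ in its usual normalization. The spectrum of $H$ is almost surely simple, because the discriminant is a nonzero polynomial in $V$. Let $\psi_1,\dots,\psi_n$ be the real normalized eigenvectors.

\begin{theorem}[Fractal dimension one]\label{thm:main}
For every $\sigma>0$ and every $\gamma>0$,
\begin{equation}\label{eq:main}
\lim_{N\to\infty}\E\,\frac1n\sum_{\alpha=1}^n\sum_{x\in\cQ}\psi_\alpha(x)^2\,\one\bigl(\psi_\alpha(x)^2\ge n^{-1+\gamma}\bigr)=0 .
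\end{equation}
Consequently, with probability tending to one, all but $o(n)$ of the eigenvectors satisfy
\begin{equation}\label{eq:entropy}
\max_{|B|\le n^{1-\gamma}}\sum_{x\in B}\psi_\alpha(x)^2=o(1),
\qquad
-\sum_{x}\psi_\alpha(x)^2\log\psi_\alpha(x)^2=(1-o(1))N\log2 .
\end{equation}
\end{theorem}

\begin{remark}
The entropy of a unit vector is at most $N\log2$, so \eqref{eq:entropy} is optimal to leading order. The set $B$ may depend on the eigenvector. The theorem concerns almost all of the mass of almost all eigenvectors. It does not bound their supremum norms or identify the level statistics.
\end{remark}

\section{Preliminaries}

We fix $\sigma>0$ and $E_0\ge1$. The energy $E$ is uniform on $[-E_0,E_0]$ and independent of $V$, and $\E$ includes the average over $E$. For a matrix $X$, we write $\|X\|$ for the operator norm and $|X|_1=\sum_{i,j}|X_{ij}|$. Inequalities, minima and positive parts of matrices are entrywise, and $\preceq$ is the order of quadratic forms.

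\subsection{The closing process and a priori estimates}\label{sec:apriori}

For a set $P\subseteq\cQ$ of open sites, define
\[
H^P=N^{-1/2}A+V\one_{P^c}-\ii\one_P,\qquad G^P(z)=(H^P-z)^{-1},\qquad S(z)=\one_P+2\ii\one_PG^P(z)\one_P .
\]
Almost surely $G^P(E)$ exists for all $P$. The identity $G^P-(G^P)^*=2\ii G^P(\one_P+\Im z)(G^P)^*$ shows that $S(z)$ is a contraction on $\C^P$ for $\Im z>0$, and that $S=S(E)$ is unitary. Both are symmetric. Put
\[
s_a=S_{aa},\qquad K_{ij}=|S_{ij}|^2\one(i\ne j),\qquad \tau_a=\sum_jK_{aj}=1-|s_a|^2 .
\]
By the rank-one resolvent formula, closing $a\in P$ changes the remaining entries according to
\begin{equation}\label{eq:close}
S_{ij}\longmapsto S_{ij}+\zeta S_{ia}S_{aj},\qquad \zeta=\frac{r}{1-rs_a},\qquad r=\frac{V_a+\ii}{V_a-\ii}.
\end{equation}
If $\tau_a=0$, nothing changes and we set $\zeta=0$.

The phase $r=(v+\ii)/(v-\ii)$ is uniform on the circle exactly when $v$ is a standard Cauchy variable. We now find approximately Cauchy components in the Gaussian law. Let $k_t=\lfloor t^{1/5}\rfloor$. Let $\nu_t$ be the density of $v$ when $r=e^{\ii\vartheta}$ and $\vartheta$ is uniform on
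\[
\{\vartheta\in\R/2\pi\mathbb Z:\operatorname{dist}(\vartheta,2\pi\mathbb Z/k_t)\ge k_t^{-2}\}.
\]
The law of $r$ has density at most $1+1/k_t$ with respect to the uniform law. By periodicity, its moments of orders $1,\dots,k_t-1$ vanish. Since $v=\cot(\vartheta/2)$, we also have $(1+v^2)\nu_t(v)\le\one(|v|\le2t^{2/5})$. Hence
\begin{equation}\label{eq:dominate}
\int_t^\infty e^{-u}(1+v^2)\nu_u(v)\,\rd u\le e^{-t+C_\sigma t^{4/5}}\varrho(v).
\end{equation}

Let $t_0$ be a large constant, so that the right side is at most $\varrho(v)/2$ at $t=t_0$. We may then attach a clock $T_x\in\{0\}\cup(t_0,\infty)$ to each site, such that the pairs $(T_x,V_x)$ are independent, $V_x$ has density $\varrho$, and
\[
\P(T_x\in\rd u,\ V_x\in\rd v)=e^{-u}\nu_u(v)\,\rd u\,\rd v\qquad(u>t_0).
\]

The \emph{closing process} starts from $P_{t_0}=\{x:T_x>t_0\}$. An open site closes when its clock rings. In addition, a predictable rule, specified later, \emph{flags} some open sites. A flagged site is closed at an extra rate $3$, by means of independent Poisson clocks. The filtration $\cF_t$ is generated by $E$, the sets $(P_u)_{u\le t}$, and the potentials outside $P_t$.

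Given $\cF_t$, the pairs $(T_x,V_x)$ with $x\in P_t$ are independent and have their original law conditioned on $T_x>t$. Thus an open site $a$ closes at rate $c_a$, where $c_a=4$ if $a$ is flagged and $c_a=1$ otherwise. The law of the revealed potential is a mixture of the $\nu_u$ with $u\ge t$. We write $\E_a$ for the expectation over this potential and set
\[
b_a=\E_a\zeta,\qquad \cB=\sum_{a}\tau_a|b_a|^2,\qquad D=S^\circ\diag(c_ab_a)S^\circ ,
\]
where $S^\circ$ is the off-diagonal part of $S$. By \eqref{eq:close}, $D_{ij}$ is the drift of $S_{ij}$.

\begin{lemma}[Increments]\label{lem:zeta}
Let $\beta_t=\exp(-t^{1/6})$. At all times $t\ge t_0$,
\begin{equation}\label{eq:zeta}
\tau_a|\zeta|\le2,\qquad \tau_a\E_a|\zeta|^2\le1+1/k_t,\qquad \tau_a|b_a|^2\le1/k_t,\qquad \|D\|_{\HS}^2\le64\cB .
\end{equation}
If $|s_a|\le s_1<1$ and $t_0$ is large in terms of $s_1$, then
\begin{equation}\label{eq:zeta2}
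|b_a|^2+\bigl|\tau_a\E_a|\zeta|^2-1\bigr|\le\beta_t .
\end{equation}
\end{lemma}

\begin{proof}
For uniform $r$, the variable $\zeta$ has mean zero, and $\tau_a|\zeta|^2$ is the Poisson kernel. The actual law of $r$ has a density $q\le1+1/k_t$, so $\|q-1\|_{L^2}^2\le1/k_t$. These facts give the first three bounds. The fourth follows from $\|S^\circ\|\le2$ and $c_a\le4$. For \eqref{eq:zeta2}, expand $\zeta$ and the Poisson kernel in powers of $r$. The nonconstant terms that survive are $O(s_1^{k_t-1})$ in total.
\end{proof}

For a quantity $Z$ evaluated at time $t$, we use the normalization
\[
\av{Z}_t=e^tn^{-1}\E Z_t,
\]
and often omit the subscript. If $\mathcal N$ is the number of flagged sites, then
\begin{equation}\label{eq:count}
\av{|P|}_{t_0}=1,\qquad \frac{\rd}{\rd t}\av{|P|}=-3\av{\mathcal N}.
\end{equation}
Every pair of distinct open sites is removed at rate at least $2$. So if a matrix $Z$ indexed by such pairs has expected rate of entrywise total variation at most $v$, then
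\begin{equation}\label{eq:pairs}
\frac{\rd}{\rd t}\av{|Z|_1}\le-\av{|Z|_1}+\av v .
\end{equation}

\subsection{Spreading of the scattering probabilities}\label{sec:spread}

\begin{definition}
A nonnegative matrix $X$, possibly rectangular, is \emph{$(\lambda,\delta)$-spread} if
\[
f^{\mathsf T}Xg\le\lambda\|f\|_1\|g\|_1+\delta\|f\|_2\|g\|_2\qquad\text{for all }f,g\ge0 .
\]
\end{definition}

The entries of such a matrix are at most $\lambda+\delta$, so it is also $(\lambda+\delta,0)$-spread.

\begin{lemma}[Initial expansion]\label{lem:initial}
There is $s_0<1$, depending only on $\sigma$ and $E_0$, with the following property. Let $\gamma_0,\delta,\varepsilon\in(0,1)$. For all large $t_0$, and then all large $N$, there are a function $\bar s=\bar s(E)$ with $|\bar s|\le s_0$ and an $\cF_{t_0}$-measurable symmetric $(2n^{\gamma_0-1},\delta)$-spread matrix $X$ such that
\[
\Av{|(K-X)_+|_1+\sum_a|s_a-\bar s|^2}_{t_0}\le\varepsilon .
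\]
\end{lemma}

Fix $0<\kappa\le(1-s_0)/8$, put $C_0=16/(1-s_0)$, and define
\[
\Psi=\sum_a(|s_a-\bar s|-\kappa)_+^2,\qquad
\ell_t=1-\av{|P|}_t+\kappa^{-2}\Av{\sum_a|s_a-\bar s|^2}_t .
\]
Our aim is to keep the loss $\ell_t$ small. We call the state at time $t$ \emph{$(\lambda,\delta,\varepsilon)$-good} if there is an $\cF_t$-measurable symmetric $(\lambda,\delta)$-spread matrix $X$ with
\[
\av{|(K-X)_+|_1+\Psi}_t\le\varepsilon .
\]
In the next two lemmas, $C,C_1\ge1$ depend only on $s_0$ and $\kappa$, and $t_0$ is large in terms of these. We write $t_2=t_1+U$.

\begin{lemma}[Short step]\label{lem:short}
Suppose that the state at time $t_1\ge t_0$ is $(\lambda,\delta,\varepsilon)$-good, where
\begin{equation}\label{eq:hyp}
\varepsilon\le1/3,\qquad U\ge\log(1/\varepsilon),\qquad \lambda+\delta\le e^{-C_1U}.
\end{equation}
Then there is a flagging rule on $(t_1,t_2]$ for which
\begin{equation}\label{eq:loss}
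\ell_{t_2}\le\ell_{t_1}+C\sqrt\varepsilon+C\int_{t_1}^{t_2}\sqrt{\beta_t}\,\rd t,
\end{equation}
and the state at time $t_2$ is $\bigl(e^{C_1U}\lambda,\ e^{C_1U}\delta^2,\ C(e^{-U/3}+\beta_{t_2})\bigr)$-good.
\end{lemma}

\begin{lemma}[Long step]\label{lem:long}
Fix $\gamma,\varepsilon\in(0,1/3)$ and let $N$ be large. Suppose that the state at time $t_1\ge\log N$ is $(\lambda,0,\varepsilon)$-good and $\ell_{t_1}\le\varepsilon$. With $n_1=ne^{-t_1}$, suppose also that
\[
n_1\ge n^\gamma,\qquad \lambda\le n_1^{-0.95},\qquad \log N\le U\le\frac{\log n_1}{20C_1}.
\]
Then there is a flagging rule on $(t_1,t_2]$ for which $\ell_{t_2}\le C\varepsilon^{1/4}$, and the state at time $t_2$ is
\[
\bigl(4\varepsilon^{-1/4}e^{(1+C_0\kappa)U}\lambda,\ 0,\ C\varepsilon^{1/4}\bigr)\text{-good}.
\]
\end{lemma}

\subsection{Proof of Lemma \ref{lem:initial}}\label{sec:initial}

Put $p=e^{-t_0}$, $\eta=p^2$, $z=E+\ii\eta$, $P=P_{t_0}$ and $G=G^P(z)$. The diagonal entries $W_x$ of $H^P$ are independent and identically distributed. They equal $-\ii$ with probability $p$, and their law dominates $\varrho/2$. We identify $\cQ$ with the subsets of $\{1,\dots,N\}$, and write $+$ for symmetric difference.

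In Steps 1--3 we condition on $E$. Error terms refer to $N\to\infty$ at fixed $p$, and are uniform in $E$. Constants $C_*$ may depend on $p$ and on the integer $d$ below.

\medskip
\emph{Step 1. A resolvent entry depends only on a subcube.}
Fix a set $I$ of $d$ coordinates. For $B\subseteq I$, let $\pi_B$ be the projection onto the face $\{y:y\cap I=B\}$. The hopping in the directions of $I$ has norm $d/\sqrt N$, and the resolvent of each face has norm at most $1/\eta$. The Neumann series in this hopping gives
\begin{equation}\label{eq:face}
\|\pi_BG\pi_{B'}\|\le C_*N^{-|B+B'|/2}
\end{equation}
for every choice of potentials in the closed lower half-plane.

Up to $o(1)$, the same series writes $N^{d/2}G_{I\emptyset}$ as a sum of $d!$ bounded terms, one for each maximal chain $\emptyset=B_0\subset\dots\subset B_d=I$. Each term involves only the faces indexed by its chain. Let $\mathcal G_I$ be generated by $(W_B)_{B\subseteq I}$, and let $f_I$ be the conditional expectation of this sum given $\mathcal G_I$. Then $|f_I|\le C_*$, and $f_I$ is a sum of functions that each depend only on the $W_B$ with $B$ in one maximal chain. We claim that
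\begin{equation}\label{eq:subcube}
\E|N^{d/2}G_{I\emptyset}-f_I|^2\to0 .
\end{equation}

Let $G^y$ be the resolvent with $W_y$ replaced by $0$, and let $\E_y$ be the expectation over $W_y$. The resolvent identity gives
\[
G_{I\emptyset}-G^y_{I\emptyset}=-W_yG_{Iy}G^y_{y\emptyset},
\qquad |G^y_{y\emptyset}|\le(1+|W_y|/\eta)|G_{y\emptyset}| .
\]
In particular $|G^y_{y\emptyset}|^2\le C_*\E_y|G_{y\emptyset}|^2$. If $y\not\subseteq I$ and $y\cap I=B$, then \eqref{eq:face} with one more coordinate gives $|G_{Iy}|^2\le C_*N^{-(d-|B|+1)}$. By the Efron--Stein inequality \cite{ES},
\[
\E\bigl|G_{I\emptyset}-\E[G_{I\emptyset}\mid\mathcal G_I]\bigr|^2
\le C_*\sum_{B\subseteq I}N^{-(d-|B|+1)}\E\|\pi_BG\delta_\emptyset\|^2\le C_*N^{-d-1}.
\]
This proves \eqref{eq:subcube}.

\medskip
\emph{Step 2. Bounds that are uniform in $p$.}
By the Schur complement formula,
\[
G_{yy}=\frac1{W_y-z-\Sigma_y},\qquad G_{y\emptyset}=\frac{-(z+\Sigma_y)G^y_{y\emptyset}}{W_y-z-\Sigma_y},
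\]
where $\Sigma_y$ does not depend on $W_y$, $\Im\Sigma_y\ge0$ and $|\Sigma_y|\le1/\eta$. The case $d=0$ of \eqref{eq:subcube}, on the event $W_\emptyset=-\ii$, shows that $\Var\Sigma_y\to0$. Define
\[
\omega=z+\E\Sigma_\emptyset,\qquad m=\E(W_\emptyset-\omega)^{-1},\qquad w=\omega+1/m,\qquad \omega'=z-w .
\]
Since $\Im m\ge\Im\omega\,\E|W_\emptyset-\omega|^{-2}$, we have
\begin{equation}\label{eq:omegaprime}
\Im\omega'\ge\eta+|m|^{-2}\Im\omega\,\Var\bigl((W_\emptyset-\omega)^{-1}\bigr).
\end{equation}
With $\bar G=(N^{-1/2}A-\omega')^{-1}$, the resolvent identity reads
\begin{equation}\label{eq:cpa}
G_{I\emptyset}=\bar G_{I\emptyset}+\sum_y\bar G_{Iy}(w-W_y)G_{y\emptyset}.
\end{equation}
The variable $(w-W_y)/(W_y-\omega)$ has mean zero. Hence
$|\E_y(w-W_y)G_{y\emptyset}|\le C_*|\Sigma_y-\E\Sigma_y||G^y_{y\emptyset}|$. Apply Cauchy--Schwarz on each face, and use \eqref{eq:face} for both $G$ and $\bar G$. This gives
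\begin{equation}\label{eq:centered}
\sum_y|\bar G_{Iy}|\,\E\bigl|\E_y(w-W_y)G_{y\emptyset}\bigr|=o(N^{-d/2}).
\end{equation}

Let $m_\sigma$ be the Stieltjes transform of the centered Gaussian law of variance $\sigma^2$, and set $h_\sigma(\xi)=-1/m_\sigma(\xi)-\xi$. On the closed upper half-plane both functions are continuous, have strictly positive imaginary part, and vanish at infinity. Take $d=0$ and expectations in \eqref{eq:cpa}. By \eqref{eq:centered} and the central limit theorem for the spectrum of $A$,
\[
m=m_1(\omega')+o(1),\qquad\text{and hence}\qquad \omega=z+h_1(\omega')+o(1).
\]

We now obtain bounds with constants $c,C$ depending only on $\sigma$ and $E_0$. The last display gives $|m|+|\omega|\le C$. Since the law of $W_\emptyset$ dominates $\varrho/2$, we get $\Im m\ge\frac12\Im m_\sigma(\omega)\ge c$, and so $|\omega'|\le C$. For the same reason, \eqref{eq:omegaprime} gives $\Im\omega'\ge c|m_\sigma(\omega)|^2\Im h_\sigma(\omega)\ge c$. Finally, $\Im\omega\ge\Im h_1(\omega')-o(1)\ge c$. Therefore
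\begin{equation}\label{eq:sbar}
\bar s:=\frac{\omega-\ii}{\omega+\ii}\quad\text{satisfies}\quad|\bar s|\le s_0<1,\qquad\text{and}\qquad \Av{\sum_a|S_{aa}(z)-\bar s|^2}_{t_0}\to0 .
\end{equation}

Next take conditional expectations given $\mathcal G_I$ in \eqref{eq:cpa}. We use \eqref{eq:centered} for $y\not\subseteq I$, and \eqref{eq:subcube} for $I$ and its subsets. Since $\bar G_{II}=m+o(1)$ and $1-m(w-W_I)=m(W_I-\omega)$, we obtain, in probability,
\[
m(W_I-\omega)G_{I\emptyset}=\bar G_{I\emptyset}+\sum_{B\subsetneq I}\bar G_{IB}(w-W_B)G_{B\emptyset}+o(N^{-d/2}).
\]
As $\Im\omega'\ge c$, the bound \eqref{eq:face} holds for $\bar G$ with constants independent of $p$. Moreover $|W_B-\omega|\ge c$ and $|w-W_B|\le C|W_B-\omega|$. Induction on $d$ gives $N^{d/2}|G_{I\emptyset}|\le C_d+o(1)$ in probability, with $C_d$ independent of $p$.

Let $\mu_d$ be the sum of $|S_{xy}(z)|^2$ over the pairs of open sites at distance $d\ge1$. Two given sites are both open with probability $p^2$, and $N^{d/2}|G_{I\emptyset}|\le C_*$. Hence
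\begin{equation}\label{eq:distances}
\av{\mu_d}_{t_0}\le4C_d^2\,p+o(1),\qquad\quad \sum_dd\,\av{\mu_d}_{t_0}\le C(p).
\end{equation}
The second bound is \eqref{eq:face} with $|I|=1$, squared and summed over the $N$ coordinates.

\medskip
\emph{Step 3. Expansion at a fixed large distance $d$.}
Set $W_\emptyset=-\ii$ and $F_I=2f_I\one(W_I=-\ii)$. Since $S(z)$ is a contraction, \eqref{eq:subcube} and symmetry give $\E|F_I|^2\le2\,d!$.

Consider the Hoeffding decomposition $F_I=\sum_{\mathbf c}F_{\mathbf c}$ into orthogonal components, where $\mathbf c$ runs over families of nonempty subsets of $I$, and $F_{\mathbf c}$ depends only on $(W_B)_{B\in\mathbf c}$. By Step 1, only chains $\mathbf c$ occur. Let $\min\mathbf c$ be the smallest set of the chain, with $\min\mathbf c=I$ for the empty chain. For $i\in I$, put
\[
F_{I,i}=\sum_{\mathbf c:\ i\in\min\mathbf c}\frac{F_{\mathbf c}}{|\min\mathbf c|}.
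\]
Then $F_I=\sum_iF_{I,i}$ and $|F_{I,i}|\le C_*$. Orthogonality and symmetry give $\E|F_{I,i}|^2\le2(d-1)!$. Also, $F_{I,i}$ depends only on the $W_B$ with $i\in B\subseteq I$. So for fixed $J$ with $|J|=d-1$, the variables $F_{J\cup\{i\},i}$, $i\notin J$, are independent. By Hoeffding's inequality and a union bound, with probability $1-o(1)$,
\begin{equation}\label{eq:regular}
\sum_{i\notin J}|F_{J\cup\{i\},i}|^2\le3(d-1)!\,N\qquad\text{for all }|J|=d-1 .
\end{equation}

Let $F^x$ be the same construction with origin $x\in P$, and call $x$ regular if \eqref{eq:regular} holds for it. For regular $x,y$ at distance $d$, set
\[
X_d(x,y)=N^{-d}\min\bigl(|F^x_{x+y}|^2,|F^y_{x+y}|^2\bigr),
\]
and let all other entries vanish. By \eqref{eq:subcube},
\begin{equation}\label{eq:Xd}
\Av{\sum_{|x+y|=d}\bigl||S_{xy}(z)|^2-X_d(x,y)\bigr|}_{t_0}\to0 .
\end{equation}

Let $\mathsf P=A/N$ and $\cM g(x)=\max_{|x+y|\le1}g(y)$. From $|F_I|^2\le d\sum_i|F_{I,i}|^2$ and \eqref{eq:regular}, we get for $g\ge0$
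\[
X_dg(x)\le3\,d!\,N^{1-d}\sum_{|J|=d-1}\cM g(x+J)\le3d\,\mathsf P^{d-1}\cM g(x).
\]
Translations commute, so $\cM\mathsf Pg\le\mathsf P\cM g$. Iterating gives $X_d^kg\le(3d)^k\mathsf P^{k(d-1)}\cM^kg$. The spectral decomposition of $\mathsf P$ gives $\mathsf P^l(x,y)\le2n^{-1}(1+e^{-2l/N})^N$.

Choose $L_0$ with $1+e^{-2L_0}\le2^{\gamma_0/4}$, and take $k=\lceil L_0N/(d-1)\rceil$. If $d$ is large in terms of $\gamma_0$, a Hamming ball of radius $k$ has at most $n^{\gamma_0/4}$ points. Thus all entries of $X_d^k$ are at most $2(3d)^kn^{-1+\gamma_0/2}$. As $X_d$ is symmetric and nonnegative, every set $B\subseteq\cQ$ with $|B|\le2n^{1-\gamma_0}$ satisfies, for large $N$,
\begin{equation}\label{eq:sse}
\|\one_BX_d\one_B\|\le\Bigl(|B|\max_{x,y}X_d^k(x,y)\Bigr)^{1/k}\le4d\,2^{-\gamma_0(d-1)/(2L_0)} .
\end{equation}

\medskip
\emph{Step 4. Real energies.}
Let $\mathsf U_u=e^{-\ii uH^P}$ and $g(u)=\|\one_P\mathsf U_u\one_P\|_{\HS}^2$. Since $\mathsf U_u$ is symmetric,
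\[
-\frac{\rd}{\rd u}\|\mathsf U_u\one_P\|_{\HS}^2=2g(u),\qquad -\frac{\rd}{\rd u}\|\mathsf U_u\|_{\HS}^2=2\|\mathsf U_u\one_P\|_{\HS}^2 .
\]
Hence $\int_0^\infty ug(u)\,\rd u\le n/4$. By Plancherel's theorem,
\[
\int_\R\|S(E)-S(E+\ii\eta)\|_{\HS}^2\,\rd E=8\pi\int_0^\infty(1-e^{-\eta u})^2g(u)\,\rd u\le2\pi\eta n .
\]
So $\av{\|S-S(z)\|_{\HS}^2}_{t_0}\le\pi p$. Replacing $S(z)$ by $S$ therefore changes the quantity in the lemma by $O(\sqrt p)$.

Choose $d_0$ so that the right side of \eqref{eq:sse}, summed over $d\ge d_0$, is at most $\delta$. Then take $p$ small. Finally choose $d_1$ so large that, by \eqref{eq:distances}, the distances above $d_1$ contribute at most $\varepsilon/4$. Set $X=K\wedge\sum_{d=d_0}^{d_1}X_d$. The bound in the lemma follows from \eqref{eq:sbar}, \eqref{eq:distances} and \eqref{eq:Xd}.

It remains to check that $X$ is spread. Given $f,g\ge0$, let $B$ be the set where $f>n^{\gamma_0-1}\|f\|_1$ or $g>n^{\gamma_0-1}\|g\|_1$. By \eqref{eq:sse}, the block $B\times B$ contributes at most $\delta\|f\|_2\|g\|_2$ to $f^{\mathsf T}Xg$. The rest contributes at most $2n^{\gamma_0-1}\|f\|_1\|g\|_1$, because the row and column sums of $X$ are at most one. \qed

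\subsection{Proof of Lemmas \ref{lem:short} and \ref{lem:long}}\label{sec:steps}

We measure the excess of $|z|^2$ over a level $x\ge0$ by
\[
\phi(z,x)=\frac{|z|^4}{|z|^2+x},\qquad\phi(0,0)=0 .
\]
This function decreases in $x$, is increasing and $1$-Lipschitz in $|z|^2$, and is at least $|z|^2/2$ when $|z|^2\ge x$.

\begin{lemma}\label{lem:phi}
Let $g\in\C$ be the gradient of $\phi(\cdot,x)$ at $z$. Then $|g|\le4\sqrt{\phi(z,x)}$. For every $y\ge0$ and every bounded complex random variable $u$,
\[
\E\phi(z+u,x+y)\le\phi(z,x)+\Re(\bar g\,\E u)+\tfrac54|\E u|^2+\min\bigl(\tfrac54\E|u|^2,\ 768\,\E|u|^4/y\bigr).
\]
\end{lemma}

\begin{proof}
Let $q=|z|^2/(|z|^2+x)$. Then $g=2z(2q-q^2)$, which gives the first claim. Half the second derivative in any unit direction is at most $6q-9q^2+4q^3\le\min(\frac54,6q)$.

Suppose first that $\E u=0$. Taylor's formula gives the bound with $\frac54\E|u|^2$. For the other bound, put $q'=|z|^2/(|z|^2+x+y)$. At level $x+y$, the value of $q$ on the segment from $z$ to $z+u$ is at most $2q'+2|u|^2/y$. Also $\phi(z,x)-\phi(z,x+y)\ge q'^2y$. Hence
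\[
\E\phi(z+u,x+y)-\phi(z,x)\le12q'\E|u|^2-q'^2y+12\E|u|^4/y\le48\,\E|u|^4/y .
\]
In general, apply this to $u-\E u$ at the point $z+\E u$, and then expand $\phi(z+\E u,x)$ at $z$.
\end{proof}

An \emph{envelope} is an adapted symmetric nonnegative matrix $X$ on the open sites, with nondecreasing entries. Suppose that closing $a$ increases $X_{ij}$ by at least a predictable amount $\Delta^a_{ij}$. Put
\[
\Phi_a=\sum_{j\ne a}\phi(S_{aj},X_{aj}),\qquad\Phi=\sum_a\Phi_a,\qquad
\mathcal C_a=\sum_{i\ne j}\min\Bigl(\tfrac54\E_a|\zeta|^2K_{ia}K_{aj},\ \frac{768\,\E_a|\zeta|^4K_{ia}^2K_{aj}^2}{\Delta^a_{ij}}\Bigr).
\]
Closing $a$ deletes $2\Phi_a$ from $\Phi$, and Lemma~\ref{lem:phi} applies to every other entry. After summing over $a$ with the rates $c_a$, the linear terms add up to at most $4\sqrt\Phi\,\|D\|_{\HS}$. The normalization in $\av\cdot$ contributes $+\Phi$. By \eqref{eq:zeta}, there is an absolute constant $C_2$ such that
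\begin{equation}\label{eq:drift}
\frac{\rd}{\rd t}\av\Phi\le\Av{\sum_a\bigl[(1-2c_a)\Phi_a+c_a\mathcal C_a\bigr]+\tfrac1{10}\Phi+C_2\cB+\partial\Phi}.
\end{equation}
Here $\partial\Phi\le0$ is the derivative of $\Phi$ due to the growth of $X$ between closings.

\begin{proof}[Proof of Lemma~\ref{lem:short}]
Let $X^0$ be the spread matrix given at time $t_1$. We will choose a small constant $\tau_*>0$, then a large constant $\Lambda$, and we set $C_1=2\Lambda+20$.

\medskip
\emph{Step 1. The envelope and the flagging rule.}
Give each open site $j$ a vector $\Xi_j\in\R^{P_{t_1}}$, initially $\delta_j$. When $a$ closes, freeze $\Xi_a$, and replace $\Xi_j$ by $\Xi_j+\frac12K_{aj}\Xi_a$ for every remaining open $j$. Here $K$ is evaluated just before the closing. This lowers $\sum_{j\text{ open}}\Xi_j$ by at least $\Xi_a/2$. Hence, coordinatewise,
\begin{equation}\label{eq:Xi}
\sum_{j\text{ open}}\Xi_j\le1,\qquad\sum_{a\text{ closed after }t_1}\Xi_a\le2 .
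\end{equation}
Define the envelope
\[
X_{ij}=\varepsilon^{-1}e^{\Lambda(t-t_1)}\,\Xi_i^{\mathsf T}X^0\Xi_j,\qquad\text{with}\qquad\Delta^a_{ij}=\tfrac12(X_{ia}K_{aj}+K_{ia}X_{aj}).
\]
Initially $\phi(S_{ij},X_{ij})\le\varepsilon K_{ij}+(K-X^0)_{ij,+}$, so $\av\Phi_{t_1}\le2\varepsilon$.

Call an entry \emph{heavy} if $K_{ij}>10X_{ij}$, and \emph{light} otherwise. Let $r_a$ be the sum of the heavy entries $K_{aj}$ in row $a$, so that $r_a\le\min(\tau_a,1.1\Phi_a)$. The flagging rule is:
\[
a\text{ is flagged if }\ r_a>\tau_a/10\ \text{ or }\ |s_a-\bar s|>\kappa .
\]

Let $L_t=\varepsilon^{-1}e^{2(t-t_1)}\le e^{3U}$. By \eqref{eq:Xi},
\begin{equation}\label{eq:columns}
\av{\#\{j:\|\Xi_j\|_1>L_t\}}_t\le\varepsilon e^{-(t-t_1)} .
\end{equation}
If $f\ge0$ is supported on open sites, or on closed sites, with $\|\Xi_j\|_1\le L_t$, then \eqref{eq:Xi} and the Schur test give
\begin{equation}\label{eq:transport}
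\Bigl\|\sum_jf_j\Xi_j\Bigr\|_1\le L_t\|f\|_1,\qquad\Bigl\|\sum_jf_j\Xi_j\Bigr\|_2\le\sqrt{2L_t}\,\|f\|_2 .
\end{equation}
So the restriction of $X$ to the sites with $\|\Xi_j\|_1\le L_t$ is $(F\lambda,F\delta)$-spread, where $F=e^{(\Lambda+8)U}$. By \eqref{eq:hyp}, its entries are at most $\varepsilon e^{-U}$. Together with \eqref{eq:columns}, this gives
\begin{equation}\label{eq:max}
\Av{\sum_a\max_iK_{ia}}\le2\av\Phi+3\varepsilon e^{-(t-t_1)} .
\end{equation}

\medskip
\emph{Step 2. The discarded mass decays.}
We take $\tau_*$ so small that $\tau_a<\tau_*$ implies $|s_a-\bar s|>2\kappa$. The number of sites with $|s_a-\bar s|>2\kappa$ is at most $\kappa^{-2}\Psi$. Hence Lemma~\ref{lem:zeta} gives
\begin{equation}\label{eq:B}
\av\cB\le\beta_t+k_t^{-1}\kappa^{-2}\av\Psi .
\end{equation}

If $\tau_a<\tau_*$, the first term of the minimum gives $\mathcal C_a\le2\tau_*$. Suppose now that $\tau_a\ge\tau_*$, so that $|\zeta|\le2/\tau_*$. The pairs for which $(i,a)$ and $(a,j)$ are both heavy contribute at most $1.3r_a^2/\tau_a$ to $\mathcal C_a$. If $(i,a)$ is light, we use the second term of the minimum with $\Delta^a_{ij}\ge X_{ia}K_{aj}/2$, and symmetrically if $(a,j)$ is light. Thus
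\[
\mathcal C_a\le1.5\,\frac{r_a}{\tau_a}\,\Phi_a+C(\tau_*)\sum_{i:\ (i,a)\text{ light}}\frac{K_{ia}^2}{X_{ia}} .
\]
On the other hand,
\[
\partial\Phi=-\Lambda\sum_{i\ne j}\frac{K_{ij}^2X_{ij}}{(K_{ij}+X_{ij})^2}\le-\frac\Lambda{121}\sum_{(i,j)\text{ light}}\frac{K_{ij}^2}{X_{ij}} .
\]
We choose $\Lambda=484\,C(\tau_*)$, which cancels the light terms in \eqref{eq:drift}. The remaining coefficient of $\Phi_a$ in the square bracket is at most $-1+0.15$ if $a$ is not flagged, and at most $-7+6$ if it is. Therefore
\begin{equation}\label{eq:Phi}
\frac{\rd}{\rd t}\av\Phi\le-\tfrac34\av\Phi+8\tau_*\kappa^{-2}\av\Psi+C_2\av\cB .
\end{equation}

Each summand of $\Psi$ is a squared distance to a disc, so its Taylor remainder is at most the squared increment. Closing $a$ changes $s_i$ by $\zeta S_{ia}^2$, and $\sum_i\E_a|\zeta|^2K_{ia}^2\le2\max_iK_{ia}$. Every site contributing to $\Psi$ is flagged. Hence
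\begin{equation}\label{eq:Psi}
\frac{\rd}{\rd t}\av\Psi\le\Av{-3\Psi+2\sqrt\Psi\,\|D\|_{\HS}+8\sum_a\max_iK_{ia}}
\le-2\av\Psi+64\av\cB+16\av\Phi+24\varepsilon e^{-(t-t_1)} .
\end{equation}
Take $\tau_*$ and $1/k_{t_0}$ smaller than a small absolute multiple of $\kappa^2$. Then \eqref{eq:B}--\eqref{eq:Psi} show that $y(t)=\av{\Phi+\Psi/64}_t$ satisfies $y'\le-y/2+C\varepsilon e^{-(t-t_1)}+C\beta_t$. Since $\beta_t$ varies slowly, it follows that
\begin{equation}\label{eq:decay}
\Av{\Phi+\Psi+\cB+\sum_a\max_iK_{ia}}_t\le C\rho_t,\qquad\rho_t:=\varepsilon e^{-(t-t_1)/2}+\beta_t .
\end{equation}

The computation in \eqref{eq:Psi} also gives
\[
\frac{\rd}{\rd t}\Av{\sum_a|s_a-\bar s|^2}\le-3\kappa^2\av{\#\{a:|s_a-\bar s|>\kappa\}}+C\sqrt{\rho_t}.
\]
A flagged site with $|s_a-\bar s|\le\kappa$ has $\Phi_a\ge\tau_*/11$, so there are at most $C\Phi$ such sites. With \eqref{eq:count}, we get $\ell_t'\le C\sqrt{\rho_t}$. This proves \eqref{eq:loss}.

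\medskip
\emph{Step 3. A second envelope.}
Call a site $j$ \emph{sound} if $\|\Xi_j\|_1\le L_t$ and $|s_j-\bar s|\le2\kappa$. For $i\ne j$, let $\chi_{ij}=1$ if $i,j$ are sound and $K_{ij}\le X_{ij}$. Let $\chi_{ij}=0$ in all other cases, and put $\widehat K_{ij}=\chi_{ij}K_{ij}$. By \eqref{eq:columns} and \eqref{eq:decay},
\begin{equation}\label{eq:hatK}
\av{|K-\widehat K|_1}_t\le C\rho_t,\qquad\widehat K_{ij}\le F(\lambda+\delta).
\end{equation}
For $i$ open and $a$ closed after $t_1$, let $Y_{ia}$ be the value of $\widehat K_{ia}$ just before $a$ closed. Put $Z=YY^{\mathsf T}$.

For a constant $R\ge1$, apply \eqref{eq:drift} to the envelope $RZ$, with the flagging rule unchanged. Here $\Delta^a_{ij}=R\widehat K_{ia}\widehat K_{aj}$. Use the second term of the minimum when $\chi_{ia}\chi_{aj}=1$, and the first otherwise. This gives $\mathcal C_a\le C/R+C\sum_i(K-\widehat K)_{ia}$. The corresponding potential $\Phi'$ therefore satisfies $\av{\Phi'}_{t_1}\le1$ and
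\[
\frac{\rd}{\rd t}\av{\Phi'}\le-\tfrac12\av{\Phi'}+C\rho_t+C/R .
\]
Consequently,
\begin{equation}\label{eq:second}
\av{|(K-RZ)_+|_1+\Psi}_{t_2}\le C\bigl(e^{-U/3}+\beta_{t_2}+1/R\bigr).
\end{equation}

\medskip
\emph{Step 4. Squaring.}
We have $\frac{\rd}{\rd t}\av{|Y|_1}\le4$, so $\av{|Y|_1}_{t_2}\le4U$. At time $t_2$, replace by zero every row $i$ of $Y$ for which $\|\Xi_i\|_1>L_{t_2}$ or $\sum_aY_{ia}>L_{t_2}$. By \eqref{eq:columns} and Markov's inequality, this adds at most $Ce^{-U}$ to \eqref{eq:second}.

The vectors $\Xi_i$ only increase, so $Y_{ia}\le\varepsilon^{-1}e^{\Lambda U}\Xi_i^{\mathsf T}X^0\Xi_a$ at time $t_2$. By \eqref{eq:transport}, $Y$ is now $(F\lambda,F\delta)$-spread. For $f\ge0$, put $v_f=(Y^{\mathsf T}f-F\lambda\|f\|_1)_+$. Testing the spread inequality against $f$ and $v_f$ gives $\|v_f\|_2\le F\delta\|f\|_2$. Also $\|v_f\|_1\le\|Y^{\mathsf T}f\|_1\le L_{t_2}\|f\|_1$. Hence
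\[
(Y^{\mathsf T}f)^{\mathsf T}(Y^{\mathsf T}g)\le2FL_{t_2}\lambda\|f\|_1\|g\|_1+v_f^{\mathsf T}v_g,
\]
so $YY^{\mathsf T}$ is $(2FL_{t_2}\lambda,F^2\delta^2)$-spread. Taking $R=e^U$ in \eqref{eq:second} finishes the proof.
\end{proof}

For the long step we keep the same flagging rule, and replace Step 4 by a concentration argument.

\begin{proof}[Proof of Lemma~\ref{lem:long}]
The hypotheses imply \eqref{eq:hyp} with $\delta=0$, so Steps 1--3 above apply. By \eqref{eq:hatK}, all entries of $\widehat K$ are at most $x_*:=n_1^{-0.9}$. Also $e^U\le n_1^{0.05}$. Since $t_1\ge\log N$, the bounds \eqref{eq:loss} and \eqref{eq:count} give, for large $N$,
\begin{equation}\label{eq:integrals}
\ell_{t_2}+\int_{t_1}^{t_2}\bigl(\sqrt{\rho_t}+\av{\mathcal N}_t\bigr)\rd t\le C\sqrt\varepsilon .
\end{equation}

\medskip
\emph{Step 1. Two martingales.}
When $a$ closes, an off-diagonal entry $K_{ij}$ changes by
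\[
2\Re(\zeta\overline{S_{ij}}S_{ia}S_{aj})+|\zeta|^2K_{ia}K_{aj} .
\]
Let $\mathsf D_a=\diag(\chi_{ia}S_{ia})_i$. The part of this change with $\chi_{ia}\chi_{aj}=1$ is the corresponding entry of the real symmetric matrix
\[
J_a=2\Re(\zeta\mathsf D_a\overline S\mathsf D_a)+|\zeta|^2\widehat K_{\cdot a}\widehat K_{a\cdot},
\]
where the real part is entrywise. Extend $J_a$ by zero to $P_{t_1}$, and let $M$ be the compensated sum of these jumps after time $t_1$.

Since $S$ is unitary, and $|\zeta|\le C$ whenever $J_a\ne0$, we have $\|J_a\|\le Cx_*$ and
\[
\sum_ac_a\E_aJ_a^2\preceq Cx_*\Bigl(\sum_a|\mathsf D_a|^2+\widehat K^2\Bigr)\preceq Cx_* .
\]
We use the trace exponential, as in \cite{AhW}. For $\theta=\pm x_*^{-1/2}$ we have $\|\theta J_a\|\le1$, and the Golden--Thompson inequality gives
\[
\Tr e^{\theta(M+J_a)}-\Tr e^{\theta M}-\theta\Tr(e^{\theta M}J_a)\le\theta^2\Tr(e^{\theta M}J_a^2).
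\]
So $\E[\Tr e^{\theta M_t}\mid\cF_{t_1}]\le ne^{CU}$, and therefore
\begin{equation}\label{eq:M}
\E\bigl[\|M_t\|\bigm|\cF_{t_1}\bigr]\le CN\sqrt{x_*}.
\end{equation}
From now on, all matrices are restricted to pairs of distinct open sites, and the diagonals of products are deleted. This at most doubles $\|M\|$.

Let $M'_{ij}$ be the compensated sum of the jumps $2\Re(\zeta\overline{S_{ij}}S_{ia}S_{aj})(1-\chi_{ia}\chi_{aj})$. We claim that
\begin{equation}\label{eq:Mprime}
\av{|M'|_1}_t\le C\sqrt{\rho_t}.
\end{equation}
Fix $t$, and let $\E^{ij}$ denote expectation conditioned on $T_i,T_j>t$. Quantities attached to $(i,j)$ are stopped when $i$ or $j$ closes, and are zero unless $i,j\in P_{t_1}$. The conditioning does not change the closing rates or laws of the other sites. If $u\le t$ and $q_{ij}$ is $\cF_u$-measurable and vanishes unless $i,j\in P_u$, then
\begin{equation}\label{eq:tagged}
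\sum_{i\ne j}\E^{ij}q_{ij}=ne^u\Av{\sum_{i\ne j}q_{ij}}_u .
\end{equation}

The process $S_{ij}$ has drift $D_{ij}$, and $\av{\|D\|_{\HS}^2}\le C$. Its predictable quadratic variation grows at rate at most $8\sum_aK_{ia}K_{aj}/\tau_a$, and these rates sum to at most $8|P|$. For the drift we use $(\int^t|D_{ij}|\,\rd u)^2\le2\int^te^{(t-u)/2}|D_{ij}|^2\rd u$. Then Doob's inequality and \eqref{eq:tagged} give
\[
\sum_{i\ne j}\E^{ij}\sup_{t_1\le u\le t}K_{ij}(u)\le Cne^t .
\]
The predictable quadratic variation of $M'_{ij}$ is at most
\[
C\sup_{u\le t}K_{ij}(u)\int_{t_1}^tv_{ij}(u)\,\rd u,\qquad v_{ij}=\sum_a(1-\chi_{ia}\chi_{aj})\frac{K_{ia}K_{aj}}{\tau_a}.
\]
By \eqref{eq:hatK}, $\av{\sum v_{ij}}_u\le C\rho_u$. Lenglart's inequality \cite{Lenglart} bounds the first absolute moment of a locally square integrable martingale started at zero by three times the mean square root of its predictable quadratic variation. With Cauchy--Schwarz and \eqref{eq:tagged}, we obtain
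\[
\av{|M'|_1}_t\le C\Bigl(\int_{t_1}^te^{u-t}\rho_u\,\rd u\Bigr)^{1/2},
\]
which proves \eqref{eq:Mprime}.

\medskip
\emph{Step 2. Comparison with a flat matrix.}
Let $\Pi_{ia}=\widehat K_{ia}/\tau_a$. Its column sums are at most $1$. Sound sites satisfy $|\tau_a-(1-|\bar s|^2)|\le4\kappa$, so its row sums are at most $1+C_0\kappa$. Define $\Theta$ by $\Theta_{t_1}=K\wedge\lambda$ and $\frac{\rd}{\rd t}\Theta=\Pi\Theta$. Then
\begin{equation}\label{eq:Theta}
0\le\Theta_{ij}\le e^{(1+C_0\kappa)U}\lambda .
\end{equation}

Each row of $\Pi$ has Euclidean norm at most $C\sqrt{x_*}$. Thus $|\Pi M|_1\le C|P_{t_1}|^{3/2}\sqrt{x_*}\,\|M\|$. The number $|P_{t_1}|$ is at most a binomial variable with mean $n_1$. So \eqref{eq:M} gives
\begin{equation}\label{eq:PiM}
\av{|\Pi M|_1}_t\le CNe^Un_1^{1/2}x_*\le n_1^{-0.3}.
\end{equation}

The jumps of $M+M'$ have compensator rate $2\Re(\overline{S_{ij}}D_{ij})+\sum_ac_a\E_a|\zeta|^2\widehat K_{ia}\widehat K_{aj}$. We can therefore write
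\[
\rd K=\Pi K\,\rd t+\rd M+\rd M'+\rd\mathcal E,
\]
where $\mathcal E$ has finite variation and consists of three parts:
\begin{itemize}
\item the drift $2\Re(\overline{S_{ij}}D_{ij})$;
\item the drift $\sum_ac_a\E_a|\zeta|^2\widehat K_{ia}\widehat K_{aj}-(\Pi K)_{ij}$;
\item the jumps $|\zeta|^2K_{ia}K_{aj}(1-\chi_{ia}\chi_{aj})$.
\end{itemize}
By Lemma~\ref{lem:zeta}, \eqref{eq:decay} and \eqref{eq:hatK}, their normalized rates of total variation are at most $C\sqrt{\rho_t}$, $C(\rho_t+\av{\mathcal N})$ and $C\rho_t$, respectively.

The remainder $\mathcal R=K-\Theta-M-M'$ satisfies $\av{|\mathcal R|_1}_{t_1}\le\varepsilon$ and
\[
\rd\mathcal R=\Pi(\mathcal R+M+M')\,\rd t+\rd\mathcal E .
\]
Since $|\Pi\mathcal R|_1\le|\mathcal R|_1$, the contribution of $\Pi\mathcal R$ is cancelled by the decay term in \eqref{eq:pairs}. Using \eqref{eq:Mprime} and \eqref{eq:PiM}, we find
\[
\frac{\rd}{\rd t}\av{|\mathcal R|_1}\le C\bigl(\sqrt{\rho_t}+\av{\mathcal N}\bigr)+n_1^{-0.3}.
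\]
By \eqref{eq:integrals}, $\av{|\mathcal R|_1}_t\le C\sqrt\varepsilon$ on $[t_1,t_2]$. Hence
\begin{equation}\label{eq:PiK}
\av{|\Pi K-\Pi\Theta|_1}_t\le C\sqrt\varepsilon .
\end{equation}

\medskip
\emph{Step 3. The second envelope is flat.}
The matrix $Z$ jumps by $\widehat K_{\cdot a}\widehat K_{a\cdot}$. Its compensator is at most
\[
4\int_{t_1}^{t_2}\Pi K\,\rd t\le4\Theta_{t_2}+4\int_{t_1}^{t_2}(\Pi K-\Pi\Theta)_+\,\rd t .
\]
By \eqref{eq:pairs} and \eqref{eq:PiK}, the last integral has $\av{|\cdot|_1}_{t_2}\le C\sqrt\varepsilon$.

Each jump of $Z$ has Hilbert--Schmidt norm at most $x_*$. So the martingale part $M''$ of $Z$ satisfies $\E[\|M''\|_{\HS}^2\mid\cF_{t_1}]\le4U|P_{t_1}|x_*^2$. As $|M''|_1\le|P_{t_1}|\,\|M''\|_{\HS}$, we get $\av{|M''|_1}_{t_2}\le n_1^{-0.3}$. We conclude that $\av{|(Z-4\Theta)_+|_1}_{t_2}\le C\sqrt\varepsilon$.

Finally, \eqref{eq:second} with $R=\varepsilon^{-1/4}$ gives
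\[
\av{|(K-4R\Theta)_+|_1+\Psi}_{t_2}\le C\varepsilon^{1/4}.
\]
Together with \eqref{eq:Theta} and \eqref{eq:integrals}, this proves the lemma.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We first run the closing process until about $n^\gamma$ sites are open. A wave entering at a typical open site still escapes through the others. Since those sites are so sparse, this forces the wave to have a large norm.

\begin{proof}
It suffices to prove \eqref{eq:main} with $2\gamma$ in place of $\gamma$, for $\gamma<1/3$. Fix $E_0$, and put
\[
t_*=(1-\gamma)\log n,\qquad\gamma_0=\gamma/100,\qquad\kappa=\gamma/(100C_0),\qquad J=\lceil20C_1/\gamma\rceil .
\]
Let $\varepsilon>0$ be small. We choose a large constant $U_0$, then a large $t_0$, and then let $N\to\infty$.

Set $U_m=U_0+m$, $t_{m+1}=t_m+U_m$, and
\[
\delta_m=\exp(-2^m-2C_1U_m),\qquad\varepsilon_0=e^{-U_0},\qquad\varepsilon_{m+1}=C(e^{-U_m/3}+\beta_{t_{m+1}}).
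\]
By Lemma~\ref{lem:initial}, the state at time $t_0$ is $(2n^{\gamma_0-1},\delta_0,\varepsilon_0)$-good, and $\ell_{t_0}\le\kappa^{-2}\varepsilon_0$. Note that $e^{C_1U_m}\delta_m^2\le\delta_{m+1}$ and $U_m\ge\log(1/\varepsilon_m)$.

We apply Lemma~\ref{lem:short} with $U=U_m$ for $0\le m<m_*:=\lceil\log_2N\rceil$. The total time is $O(\log^2N)$, so the parameter $\lambda$ stays below $n^{\gamma_0-1+o(1)}$, and \eqref{eq:hyp} holds at every step. The errors in \eqref{eq:loss} sum to at most $Ce^{-U_0/6}+C\int_{t_0}^\infty\sqrt{\beta_t}\,\rd t$. Also $\delta_{m_*}\le e^{-N}\le n^{-1}$. For large $U_0$ and $t_0$, the state at time $t_{m_*}\ge\log N$ is therefore $(n^{\gamma_0-1+o(1)},0,\varepsilon)$-good, and $\ell_{t_{m_*}}\le\varepsilon$.

Next divide $[t_{m_*},t_*]$ into $J$ equal intervals, and apply Lemma~\ref{lem:long} to each in turn. Their length is at most $\gamma\log n/(20C_1)$. At the start of each interval, $n_1\ge n^\gamma$ and
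\[
\lambda n_1\le n^{\gamma_0+C_0\kappa+o(1)}\le n^{\gamma/20}\le n_1^{0.05},
\]
as the lemma requires. Each application replaces $\varepsilon$ by $C\varepsilon^{1/4}$, and neither $C$ nor $J$ depends on $\varepsilon$. Thus, for any $\varepsilon'>0$, we can arrange that $\ell_{t_*}\le\varepsilon'$ for all large $N$.

Let $\P^x$ denote probability conditioned on $T_x>t_*$. A site with $|s_x-\bar s|\le\kappa$ has $\tau_x\ge c_0:=(1-s_0)/2$. By the definition of $\ell_{t_*}$,
\begin{equation}\label{eq:transparent}
\frac1n\sum_x\P^x\bigl(x\in P_{t_*},\ \tau_x(t_*)\ge c_0\bigr)\ge1-\varepsilon' .
\end{equation}

We now return to the self-adjoint operator $H$. Let $\psi=\psi^{x,E}$ be the vector with $\psi(x)=1$ that solves $(H-E)\psi=0$ at all sites other than $x$. It is almost surely well defined and real, and it does not depend on $(T_x,V_x)$. If $x\in P$, then
\[
(H^P-E)\psi=\xi\delta_x-(V+\ii)\one_{P\setminus\{x\}}\psi,\qquad\Im\xi=-1 .
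\]
Apply $G^P(E)$, and use $|\xi|\ge1$ and $\|\one_PG^P(E)\one_P\|\le1$. For $P=P_{t_*}$, this gives
\[
\tau_x=4\|\one_{P\setminus\{x\}}G^P(E)\delta_x\|^2\le16\sum_{y\ne x:\ T_y>t_*}(1+V_y^2)\psi(y)^2 .
\]
By \eqref{eq:dominate}, the conditional $\P^x$-expectation of the right side, given $V$ and $E$, is at most $n^{-1+\gamma+o(1)}\|\psi\|^2$. Markov's inequality and \eqref{eq:transparent} give
\[
\frac1n\sum_x\P\bigl(\|\psi^{x,E}\|^2\le n^{1-2\gamma}\bigr)\le\varepsilon'+o(1).
\]
The left side does not involve the closing process. Since $\varepsilon'$ is arbitrary, it tends to zero.

The last step is spectral averaging, as in \cite{SW}. Fix all potentials except $V_x$. The eigenvalues whose eigenvectors do not vanish at $x$ are the solutions $E$ of $V_x=E+\Sigma_x(E)$, where $\Sigma_x$ is now the self-energy of $H$ at $x$. The right side has derivative $\|\psi^{x,E}\|^2$, and the normalized eigenvector has $\psi_\alpha(x)^2=\|\psi^{x,E}\|^{-2}$. Write $E_\alpha$ for the eigenvalue of $\psi_\alpha$. Changing variables from $V_x$ to $E$ gives
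\[
\E\sum_{\alpha:\,|E_\alpha|\le E_0}\psi_\alpha(x)^2\one\bigl(\psi_\alpha(x)^2\ge n^{-1+2\gamma}\bigr)
\le2E_0\|\varrho\|_\infty\,\P\bigl(\|\psi^{x,E}\|^2\le n^{1-2\gamma}\bigr).
\]
The average of the right side over $x$ tends to zero. The other eigenvectors contribute at most $(1+\sigma^2)/E_0^2$, because $n^{-1}\E\Tr H^2=1+\sigma^2$. Letting $E_0\to\infty$ proves \eqref{eq:main}.

By a diagonal argument, \eqref{eq:main} also holds for some sequence $\gamma_N\to0$. By Markov's inequality, with probability tending to one, all but $o(n)$ eigenvectors have mass $1-o(1)$ on the sites where $\psi_\alpha(x)^2<n^{-1+\gamma_N}$. Both statements in \eqref{eq:entropy} follow.
\end{proof}

\section{Open problems}\label{sec:open}

\begin{enumerate}
\item {\bf Every eigenvector.} The proof discards a small fraction of the sites and of the energies. Does every eigenvector with $|E_\alpha|\le E_0$ satisfy \eqref{eq:entropy}? How large is its supremum norm?

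\item {\bf Level statistics and entanglement.} The local eigenvalue statistics in the middle of the spectrum are expected to be those of the GOE, and the eigenvectors are expected to have maximal entanglement entropy to leading order. Neither follows from Theorem~\ref{thm:main} alone.

\item {\bf Growing disorder.} Our constants depend on $\sigma$. Comparison with the tree of degree $N$ suggests that the fractal dimension remains one until $\sigma$ is of order $\sqrt N\log N$.

\item {\bf Other potentials.} The decomposition \eqref{eq:dominate} uses the unbounded support of the Gaussian law, so bounded potentials need a new argument. For spin glasses with few-body interactions the potential is strongly correlated, and sites cannot be opened independently.
\end{enumerate}

\end{document}
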